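\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\setlist[enumerate]{label=\textnormal{(\arabic*)}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~\ref{thm:smoothing}}
\newtheorem*{thmB}{Theorem~\ref{thm:BN}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newcommand{\K}{\mathbf K}
\newcommand{\kk}{\mathbf k}
\newcommand{\R}{\mathbf R}
\newcommand{\m}{\mathbf m}
\newcommand{\g}{\mathfrak g}
\newcommand{\X}{\mathfrak X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\DeclareMathOperator{\ord}{ord}
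\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}

\title{Smoothing of limit linear series on curves with arbitrary dual graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the limits of linear series of any degree and rank on very general stable curves with arbitrary dual graph, when the components have large genus with respect to the rank and to their number of nodes. The conditions are those of Eisenbud and Harris at the nodes, together with the triviality of a matrix holonomy around the cycles of the graph. This gives a converse to the reduction of linear series of Amini and Esteves, and a Brill--Noether theorem for limit linear series in every topological type. We also show that our bound on the genera has the right order of growth, and that both results fail for components of small genus.
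\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Which collections of linear series on the components of a nodal curve are limits of linear series on smooth curves? Eisenbud and Harris \cite{EH86} settled this question for general curves of compact type, and asked for a theory covering the other stable curves \cite{EH84}.

Much is now known about the structure that a limit must have. Amini and Esteves \cite{AE24} show that a degenerating linear series leaves on any nodal curve a collection of spaces of sections, organized by a tiling of a simplex by polymatroids. The converse problem is to decide which data on the nodal curve come from a linear series. In rank at least two, the available smoothing theorems concern special dual graphs or the canonical series, or they assume that a space of limit linear series has the expected dimension.

In this paper we solve the converse problem for every dual graph, every degree and every rank, for curves whose components are very general and of large genus. The answer depends only on finitely many Taylor coefficients at the nodes, and no dimension hypothesis has to be checked. Components of small genus with three or more nodes, and in particular totally degenerate curves, are not covered. We show by example that the answer is different for them.

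We now describe the results and their relation to earlier work.

\subsection{Limit linear series and holonomy}
Let $\kk=\mathbb C$, and let $\K=\mathbb C((t^{\mathbb R}))$ be the field of Hahn series, with valuation ring $\R$. Let $C$ be a singular stable curve of genus $g$ over $\kk$, with dual graph $G=(V,E)$. For $v\in V$, let $C_v$ be the normalization of the corresponding component, $g_v$ its genus, and $n_v$ the valence of $v$. We regard $C_v$ as an $n_v$-pointed curve.

A smoothing of $C$ over $\R$ has a local equation $xy=\pi_e$ at each node $e$, with $\pi_e=a_et^{\ell_e}$. The $\ell_e$ are the edge lengths of the tropical curve, and the $a_e$ give the direction along which $C$ is approached. We call $(C,\pi)$ an \emph{enriched curve}.

A space of rational functions of dimension $r+1$ on the generic fiber contains, for each vertex $v$, the lattice $M_v$ of functions that are regular along $C_v$. This lattice reduces to a space $U_v$ of rational functions on $C_v$. After chains of rational curves are inserted at the nodes, the space has near each node a basis that behaves like a set of distinct monomials. A \emph{limit $\g^r_d$} on $(C,\pi)$ is an abstract vector space with lattices and reduction maps having this property; see Definition~\ref{def:lls}. No smoothing enters the definition.

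In concrete terms, spaces $U_v$ underlie a limit linear series if and only if they satisfy two conditions (Proposition~\ref{prop:holonomy}). First, at each node $e$, the orders $s_{e,0},\dots,s_{e,r}$ on one branch are opposite to those on the other. Second, the matrices of bases adapted to the two branches have lifts $A_e,A_{\bar e}\in\GL_{r+1}(\R)$ such that
\begin{equation}\label{eq:holonomy}
\prod_{e\in\gamma}A_e\,\mathrm{diag}\bigl(\pi_e^{-s_{e,0}},\dots,\pi_e^{-s_{e,r}}\bigr)\,A_{\bar e}^{-1}=1
\qquad\text{for every closed walk }\gamma.
\end{equation}
On a tree the second condition is empty, and one recovers the refined limit series of \cite{EH86}.

\subsection{The smoothing theorem}
We say that $C$ is \emph{large for rank $r$} if the inequality
\begin{equation}\label{eq:large}
g_v\geq 4(r+1)^2\,n_v
\end{equation}
holds at every vertex with $n_v\geq3$ and, in case $G$ is a cycle, at one vertex at least. The degree plays no role in this condition.

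\begin{thmA}[Smoothing theorem]
Let $(C,\pi)$ be an enriched stable curve. Assume that $C$ is large for rank $r$ and that each pointed curve $C_v$ is very general, or else that $r\leq1$. Then every limit $\g^r_d$ on $(C,\pi)$ is realized by a linear series on some smoothing of $(C,\pi)$.
\end{thmA}

Here both the edge lengths and the direction are arbitrary. Since every linear series gives rise to a limit linear series (Proposition~\ref{prop:specialization}), the two conditions above describe exactly the limits of linear series along all degenerations to $C$.

\subsection{Prescribed smoothings and the Brill--Noether theorem}
The lattices $M_v$ determine the reduction spaces $W_h$ of \cite{AE24}, and with them the fundamental collection and the tiling of the simplex. When the direction is very general, these can be realized on a smoothing given in advance. Put $\rho(g,r,d)=g-(r+1)(g-d+r)$.

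\begin{thmB}
Let $(C,\pi)$ be a very general enriched curve, with arbitrary dual graph and arbitrary edge lengths, and assume that $C$ is large for rank $r$.
\begin{enumerate}
\item For every smoothing of $(C,\pi)$, every limit $\g^r_d$ has the same reduction as a linear series on the generic fiber.
\item There is a limit $\g^r_d$ on $(C,\pi)$ if and only if $\rho(g,r,d)\geq0$.
\end{enumerate}
\end{thmB}

\subsection{The hypothesis on the genera}
The bound \eqref{eq:large} in the smoothing theorem is optimal up to the constant. For all $r\geq2$ and $n\geq3$, the conclusion fails on certain curves having a component with $n$ nodes and genus less than $nr(r-1)/18$; see Proposition~\ref{prop:optimal}. The Brill--Noether statement also needs a hypothesis. In Proposition~\ref{prop:K23} we find a limit $\g^2_7$ on a very general enriched curve of genus $8$ with dual graph $K_{2,3}$, although $\rho(8,2,7)=-1$.

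\subsection{Petri tensors}
The lattices of a limit linear series define a vector bundle on every smoothing, and the problem becomes that of lifting one section of a bundle while the curve is allowed to move. The obstructions are detected by tensors $\sum f_i\otimes\omega_i$ on the components that satisfy $\sum f_i\omega_i=\sum df_i\,\omega_i=0$ and have total order at least $-1$ at the nodes. We call them Petri tensors.

The main step, Theorem~\ref{thm:petri}, implies that on a very general pointed curve the linear series carrying such a tensor form a locus whose codimension grows linearly with the genus. To prove it, we follow the leading form of the tensor along a chain of elliptic curves. A residue computation shows that this form cannot be independent of the moduli of two consecutive links. As its transcendence degree is bounded in terms of $r$, the chain cannot be long.

\subsection{Related work}

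\subsubsection{Smoothing theorems}
Osserman \cite{Oss19} defined limit linear series on all nodal curves. For curves of pseudocompact type, he proved a smoothing theorem under the hypothesis of expected dimension, and he verified this hypothesis in a number of cases \cite{Oss16}. He \cite{He} and He and Zhang \cite{HZ} obtained further results of this kind, the latter through configurations of lattices. Cartwright, Jensen and Payne \cite{CJP15} treated chains of loops. Limits of canonical series on general curves were described by Esteves and Medeiros \cite{EM02} for two components, and by Amini, Esteves and Garcez \cite{AEG} for all dual graphs.

For pencils, the smoothing problem is solved by admissible covers and harmonic morphisms \cite{HM82,ABBR15}, and an exact criterion is due to Luo and Manjunath \cite{LM}. The case $r\leq1$ of Theorem~\ref{thm:smoothing} is therefore essentially known. Condition \eqref{eq:holonomy} plays a role similar to that of the global residue condition for differentials \cite{BCGGM}.

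\subsubsection{Lattices and vector bundles}
Our definition records the output of the reduction procedures of Amini and Baker \cite{AB15} and Amini and Esteves \cite{AE24}. The subdivision on which slopes become constant appears in \cite{AG22,JP22}. The idea of viewing a limit linear series as a vector bundle coming from the tropical curve underlies the logarithmic linear series announced by Battistella, Carocci and Wise \cite{BCW26}.

\subsubsection{Petri maps}
The two equations defining a Petri tensor are those of the maps $\mu_0$ and $\mu_1$ of Arbarello and Cornalba \cite{AC81}. Tracking the order of a tensor along a chain is the method of Eisenbud and Harris \cite{EH83}, adapted to elliptic chains by Welters \cite{Wel85}. For two marked points, see also \cite{COP19}. With three or more marked points, the orders alone give no contradiction, and this is why we study leading forms.

\subsection{Organization of the paper}
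Section~\ref{sec:lls} sets up limit linear series. Section~\ref{sec:petri} contains the estimate on Petri tensors, which is turned into a dimension bound in Section~\ref{sec:framed}. These two sections concern only complex curves. Theorems~\ref{thm:smoothing} and~\ref{thm:BN} are proved in Sections~\ref{sec:smoothing} and~\ref{sec:BN}. Section~\ref{sec:complements} gives the examples.

\section{Limit linear series on enriched curves}\label{sec:lls}

The field $\K$ is algebraically closed and has no proper immediate extension \cite{Poo93}. We denote by $\m$ the maximal ideal of $\R$. A complex point of a moduli space is \emph{very general} if it lies in no proper closed subset defined over $\Qbar$.

\subsection{Enriched curves}
Let $C$ be a connected nodal curve over $\kk$. For an oriented edge $e=uv$ of its dual graph, let $\bar e$ be the opposite edge and $p_e\in C_u$ the corresponding branch. Fix a local parameter $z_e$ at $p_e$.

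An \emph{enrichment} assigns to each edge a monomial $\pi_e=\pi_{\bar e}=a_et^{\ell_e}$, with $a_e\in\kk^\times$ and $\ell_e>0$. A \emph{smoothing} of $(C,\pi)$ is a flat projective curve $\X$ over $\R$ with special fiber $C$, given \'etale locally at each node $e$ by $xy=\pi_e$, where $x$ and $y$ restrict to $z_e$ and $z_{\bar e}$ up to terms of higher order. Its generic fiber is denoted by $X$. Every stable model over $\R$ of a smooth curve is a smoothing of an enrichment of its special fiber.

A \emph{subdivision} of $(C,\pi)$ is obtained by inserting chains of projective lines at the nodes, with parameters $z$ and $1/z$ at $0$ and $\infty$, and by factoring each $\pi_e$ into monomials indexed by the new nodes. Smoothings of $(C,\pi)$ and of a subdivision correspond to each other. In one direction we add points of the skeleton to the semistable vertex set, and in the other we contract the chains.

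\subsection{Limit linear series}
A \emph{lattice} in a $\K$-vector space is the $\R$-span of a basis.

\begin{defi}\label{def:lls}
A \emph{limit $\g^r_d$} on $(C,\pi)$ consists of a subdivision $C'$ whose dual graph $(V',E')$ has no loops, a divisor $D$ of degree $d$ on the smooth locus of $C'$, a $\K$-vector space $H$ of dimension $r+1$, and, for each $v\in V'$, a lattice $M_v\subset H$ and an $\R$-linear map $\red_v\colon M_v\to\kk(C_v)$ with kernel $\m M_v$. We denote the image of $\red_v$ by $U_v$, and require the following.
\begin{enumerate}
\item Each nonzero $f\in U_v$ satisfies $\mathrm{div}(f)+D\geq0$ on $C_v$ away from the nodes.
\item For each edge $e=uv$, there are distinct integers $s_0,\dots,s_r$ and a basis $f_0,\dots,f_r$ of $M_u$ such that the $\pi_e^{-s_i}f_i$ form a basis of $M_v$, and
\[
\red_u(f_i)=z_e^{s_i}+\cdots,\qquad \red_v(\pi_e^{-s_i}f_i)=z_{\bar e}^{-s_i}+\cdots,
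\]
where the dots stand for terms of higher order. We call $(f_i)$ an \emph{edge basis}.
\end{enumerate}
\end{defi}

For $h\colon V'\to\mathbb R$, let $W_h\subset\bigoplus_vU_v$ be the image of $\bigcap_vt^{h(v)}M_v$ under the map $f\mapsto(\red_v(t^{-h(v)}f))_v$. The \emph{reduction} of the limit linear series is the collection formed by $C'$, $D$, the $U_v$ and the $W_h$. It consists of objects over $\kk$. Taking $h$ very negative on $V'\smallsetminus V$ gives the spaces considered in \cite[Section~7]{AE24}.

\subsection{Specialization}
We write a linear series on $X$ as a pair $(\mathbf D,\mathbf H)$, with $\mathbf H\subset H^0(X,\cO(\mathbf D))\subset\K(X)$. It \emph{realizes} a limit linear series if two conditions hold. The points of $\mathbf D$ specialize to smooth points of $C'$, and $\mathbf D$ specializes to $D$. Moreover, there is an isomorphism $H\simeq\mathbf H$ under which $M_v$ is the set of functions with $\val_v\geq0$, and $\red_v$ is restriction to $C_v$.

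\begin{prop}\label{prop:specialization}
Every linear series $(\mathbf D,\mathbf H)$ of degree $d$ and rank $r$ on a smoothing of $(C,\pi)$ realizes a limit $\g^r_d$ on $(C,\pi)$.
\end{prop}

\begin{proof}
Subdivide so that there are no loops and the points of $\mathbf D$ specialize to smooth points. Let $u$ be any point of the skeleton. It is of type 2, since the value group is $\mathbb R$. By \cite[Lemma~4.3]{AB15}, the reduction of $\mathbf H$ at $u$ has dimension $r+1$. Hence $M_u=\{f:\val_uf\geq0\}$ is a lattice, and any elements whose reductions form a basis are a basis of it.

Fix a direction at $u$ along the skeleton. Choose a basis $f_i$ of $M_u$ whose reductions have distinct orders $s_i$ and leading coefficient one at the corresponding branch. Let $e$ be a segment issuing from $u$ in this direction, so short that no $f_i$ has a zero or a pole on its open annulus. Near the node $xy=\pi_e$ defined by $e$, we then have $f_i=x^{s_i}\epsilon_i$, where $\epsilon_i$ is a unit with value one at the node. Thus $\pi_e^{-s_i}f_i=y^{-s_i}\epsilon_i$, and $(f_i)$ is an edge basis for $e$. After rescaling, it is one for any subsegment as well.

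By compactness, finitely many such segments cover the skeleton. Their endpoints give the required subdivision. Condition (1) of Definition~\ref{def:lls} is clear.
\end{proof}

\subsection{The holonomy condition}
Fix $C'$, $D$ and spaces $U_v\subset\kk(C_v)$ of dimension $r+1$ satisfying Condition (1) of Definition~\ref{def:lls}. Assume that, for each $e=uv$, the orders $s_{e,i}$ of $U_u$ at $p_e$ and the orders $s_{\bar e,i}$ of $U_v$ at $p_{\bar e}$ can be indexed so that $s_{\bar e,i}=-s_{e,i}$. Fix a basis of each $U_v$. For each oriented edge, choose $\bar A_e\in\GL_{r+1}(\kk)$ whose $i$-th column represents an element of the form $z_e^{s_{e,i}}+\cdots$.

\begin{prop}\label{prop:holonomy}
The $U_v$ underlie a limit linear series if and only if the $\bar A_e$ have lifts $A_e\in\GL_{r+1}(\R)$ satisfying \eqref{eq:holonomy}.
\end{prop}

\begin{proof}
Given a limit linear series, lift the chosen bases to isomorphisms $\beta_v\colon\R^{r+1}\to M_v$. If $s_j>s_i$, adding a constant multiple of $f_j$ to $f_i$ in an edge basis changes $\red_u(f_i)$ and does not change $\red_v(\pi_e^{-s_i}f_i)$. The same holds with $u$ and $v$ exchanged. So we may arrange that the matrices $A_e$ and $A_{\bar e}$ of the bases $(f_i)$ and $(\pi_e^{-s_i}f_i)$ lift $\bar A_e$ and $\bar A_{\bar e}$. The factor of $e$ in \eqref{eq:holonomy} is then $\beta_u^{-1}\beta_v$, and the product telescopes.

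Conversely, if \eqref{eq:holonomy} holds, the factors can be written as $\beta_u^{-1}\beta_v$ with $\beta_v\in\GL_{r+1}(\K)$. We take $H=\K^{r+1}$ and $M_v=\beta_v\R^{r+1}$, and define $\red_v$ by the chosen basis of $U_v$.
\end{proof}

\begin{remark}
The condition is algebraic in the $\bar A_e$. The solutions of \eqref{eq:holonomy} over $\K$ form a variety of codimension $(r+1)^2b_1(G)$, and the condition says that $(\bar A_e)$ lies on the special fiber of its closure over $\R$; see \cite[Section~4]{Gub13}. This special fiber depends only on the graph, the $\pi_e$ and the orders.
\end{remark}

\section{Petri tensors on general curves}\label{sec:petri}

In this section we prove the estimate on which the smoothing theorem rests.

\subsection{Orders and leading forms}
Let $Y$ be a smooth projective curve and $L$ a line bundle on it. A \emph{tensor} for $L$ is a finite sum $S=\sum f_i\otimes\omega_i$, where the $f_i$ are rational sections of $L$, the $\omega_i$ are rational sections of $\Omega_Y\otimes L^{-1}$, and the tensor product is over the ground field. Its \emph{rank} is the least possible number of terms. It is \emph{regular} on an open set if the $f_i$ and $\omega_i$ can be chosen regular there.

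We view $S$ as a rational section of a line bundle on $Y\times Y$. A local parameter at $p\in Y$ and a trivialization of $L$ near $p$ give an expansion
\[
S=\sum c_{ab}\,x^ay^b\,dy
\]
at $(p,p)$. The \emph{order} $\ord_pS$ is the least value of $a+b$ with $c_{ab}\neq0$. The terms of that total degree make up the \emph{leading form} of $S$ at $p$, which is well defined up to a scalar. Replacing $L$ by $L(jp)$ preserves the order and multiplies the leading form by $(x/y)^j$.

We call $S$ a \emph{Petri tensor} if it is nonzero and vanishes to order at least two along the diagonal. The latter condition means that $\sum f_i\omega_i=0$ and $\sum df_i\,\omega_i=0$. The leading forms of a Petri tensor are divisible by $(x-y)^2$.

\begin{lemma}\label{lem:rank}
A nonzero tensor of rank at most $r+1$ vanishes to order at most $r$ along the diagonal, and each of its leading forms has at most $r+1$ terms. In particular, Petri tensors have rank at least three.
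\end{lemma}

\begin{proof}
Take the $f_i$ linearly independent. Their Wronskian is nonzero, which gives the first assertion. For the second, take the $f_i$ with distinct orders at $p$. The leading monomials of the $f_i\otimes\omega_i$ are then distinct, so they cannot cancel.
\end{proof}

Let $(L,U)$ be a $\g^r_d$ on a curve of genus $h$, with vanishing orders $a_{j,0}<\dots<a_{j,r}$ at marked points $p_j$. Its \emph{adjusted Brill--Noether number} is $\rho(h,r,d)-\sum_{j,i}(a_{j,i}-i)$.

\begin{thm}\label{thm:petri}
Let $(Y,p_0,\dots,p_n)$ be a very general pointed curve of genus $h$.
\begin{enumerate}
\item If $n=1$, then every Petri tensor $S$ that is regular away from $p_0$ and $p_1$ satisfies $\ord_{p_0}S+\ord_{p_1}S\leq-2$.
\item Let $n\geq2$ and $h\geq1$. Let $(L,U)$ be a linear series of rank $r$, with adjusted Brill--Noether number $\rho$ with respect to $p_0,\dots,p_n$. Suppose there is a Petri tensor $\sum f_i\otimes\omega_i$ with $f_i\in U$, which is regular away from $p_1,\dots,p_n$ and has order at least $-1$ at these points. Then
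\[
h<4\rho+2n(r^2-1).
\]
\end{enumerate}
\end{thm}

The proof occupies the remainder of the section.

\subsection{Specialization of tensors}
Let $\mathcal Y$ be a family of pointed curves over $\kk[[t]]$, with smooth generic fiber and special fiber of compact type. Since the relative Jacobian is an Abelian scheme, every line bundle $L$ on the generic fiber extends to a line bundle $\cL$ on $\mathcal Y$.

\begin{lemma}\label{lem:specialize}
Let $S$ be a Petri tensor for $L$, regular away from the marked points. Each component $Z$ of the special fiber carries a Petri tensor $S_Z$ for $\cL|_Z$, regular away from the nodes and marked points, with the following properties.
\begin{enumerate}
\item The rank of $S_Z$ is at most that of $S$, and its order at each marked point is at least that of $S$.
\item At a node $q\in Z\cap Z'$, we have $\ord_qS_Z+\ord_qS_{Z'}\geq-2$. In case of equality, the coefficient of $x^a$ in the leading form of $S_Z$ equals that of $x^{-a}$ in the leading form of $S_{Z'}$, up to a scalar independent of $a$.
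\end{enumerate}
\end{lemma}

\begin{proof}
Write $S=\sum f_i\otimes\omega_i$ with the least number of terms, where the $f_i$ are regular along $Z$ and have independent restrictions to $Z$. Multiply $S$ by a power of $t$ so that the $\omega_i$ are regular along $Z$ and do not all vanish there. The restriction $S_Z$ is a Petri tensor satisfying (1).

Let $zz'=t^N$ be the equation of $\mathcal Y$ at $q$, with $z$ a parameter on $Z$. Expanding both factors as Laurent series in $z$, we get $S=\sum c_{ab}x^ay^b\,dy/y$ with $c_{ab}\in\kk((t))$. The terms that survive in $S_Z$ are those minimizing $\val c_{ab}$. Those that survive in $S_{Z'}$ minimize $\val c_{ab}+N(a+b)$, and appear there with exponents $(-a,-b)$.

Let $\alpha$ be the least value of $a+b$ in the first set, and $\alpha'$ the greatest in the second. The orders of $S_Z$ and $S_{Z'}$ at $q$ are $\alpha-1$ and $-\alpha'-1$. Comparing the two minima gives $\alpha'\leq\alpha$. If $\alpha'=\alpha$, the two sets contain the same terms of total degree $\alpha$. This proves (2).
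\end{proof}

\subsection{Tensors on an elliptic curve}
Fix an elliptic curve $A$ with a Weierstrass equation over $\mathbb Q$. Let $z$ be its uniformizing coordinate and $\zeta$ its Weierstrass zeta function. Let $\tau\in A$ be a point of infinite order. In this subsection, all tensors are regular away from $0$ and $\tau$. We call a line bundle \emph{special} if it is of the form $\cO(a(0)+b(\tau))$.

For each integer $m\neq0$, let $f_m$ be the function with divisor $(m\tau)+(m-1)(0)-m(\tau)$ and leading term $z^{m-1}$ at $0$. Thus $f_1=1$, and for $m\neq1$ the orders of $f_m$ at $0$ and $\tau$ are $m-1$ and $-m$. By Riemann--Roch, the $f_m$ form a basis of the functions regular away from $0$ and $\tau$. We have
\begin{equation}\label{eq:fm}
\frac{f_m'}{f_m}=\zeta(z-m\tau)+(m-1)\zeta(z)-m\zeta(z-\tau),
\qquad f_m=z^{m-1}(1-\psi_mz+\cdots),
\end{equation}
where
\[
\psi_m=\zeta(m\tau)-m\zeta(\tau).
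\]
As a function of $\tau$, $m\psi_m$ is the logarithmic derivative of the $m$-th division polynomial. So $\psi_m$ is a rational function on $A$ defined over $\mathbb Q$. We have $\psi_{-m}=-\psi_m$ and $\psi_1=0$. The functions $\psi_m$ with $m\geq2$ are linearly independent, because $\psi_m$ has poles at the points of exact order $m$ and $\psi_2,\dots,\psi_{m-1}$ do not.

\begin{lemma}\label{lem:elliptic-order}
Every Petri tensor $S$ on $A$, for any line bundle, satisfies $\ord_0S+\ord_\tau S\leq-2$.
\end{lemma}

\begin{proof}
We may twist $L$ at $0$ and $\tau$, and so assume that it has degree zero. Suppose $L$ is not special. Its sections away from $0$ and $\tau$ then have a basis indexed by $a\in\mathbb Z$, with orders $a$ at $0$ and $-a-1$ at $\tau$. The same holds for $L^{-1}$. As the orders at each point are distinct, the order of a tensor is the least order of a basis tensor occurring in it. The two orders of each basis tensor add up to $-2$, whence the inequality.

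If $L$ is special, we may take it trivial and use the basis $f_m$. If the inequality fails, each basis tensor occurring in $S$ has a factor $f_1=1$. So $S=(f\otimes1+1\otimes\tilde f)\,dy$. The Petri equations give $\tilde f=-f$ and $df=0$, whence $S=0$, a contradiction.
\end{proof}

The next lemma analyzes the case of equality.

\begin{lemma}\label{lem:rigidity}
Let $w\geq4$, and let $S$ be a Petri tensor for $\cO_A$ with $\ord_0S=w-2$ and $\ord_\tau S=-w$. Write its leading forms at $0$ and $\tau$ as
\[
\sum_mc_m\,x^{m-1}y^{w-m-1}dy\qquad\text{and}\qquad\sum_mc_m^*\,x^{-m}y^{m-w}dy.
\]
Assume that the point $\tau$ is transcendental over the field generated by the $c_m$. Then both sequences $(c_m)$ and $(c_m^*)$ are invariant under $m\mapsto w-m$. Moreover, $c_0=0$ and $c_0^*\neq0$.
\end{lemma}

\begin{proof}
Put $m'=w-m$. Listing the basis tensors of order at least $w-2$ at $0$ and at least $-w$ at $\tau$, we find $S=\Phi\,dy$ with
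\[
\Phi=\sum_{m\neq0,w}c_m\,f_m\otimes f_{m'}+\beta\,1\otimes f_w+\beta'f_w\otimes1.
\]
In particular, $c_0=c_w=0$. Since $(x-y)^2$ divides the leading form at $0$, we have
\begin{equation}\label{eq:moments}
\sum c_m=\sum mc_m=0.
\end{equation}
The derivative of $\Phi$ in the first variable vanishes on the diagonal. After division by $f_w$, this reads
\begin{equation}\label{eq:derivative}
\sum_mc_m\,\frac{f_mf_{m'}}{f_w}\cdot\frac{f_m'}{f_m}+\beta'\,\frac{f_w'}{f_w}=0.
\end{equation}
The function $f_mf_{m'}/f_w$ has simple poles at $0$ and $w\tau$ and no others. Its expansion at $0$ is $z^{-1}+(\psi_w-\psi_m-\psi_{m'})+\cdots$, so its residue at $w\tau$ is $-1$. By \eqref{eq:fm}, the value of $f_m'/f_m$ at $w\tau$ is $\psi_{m'}$ plus an affine function of $m$. Taking the residue of \eqref{eq:derivative} at $w\tau$ and using \eqref{eq:moments}, we obtain the first of the formulas
\begin{equation}\label{eq:beta}
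\beta'=\sum c_m\psi_{m'},\qquad\beta=\sum c_m\psi_m.
\end{equation}
The second follows by exchanging the variables. The residue of \eqref{eq:derivative} at $0$ gives
\[
0=\sum c_m\bigl(-\psi_m+(m-1)(\psi_w-\psi_m-\psi_{m'})\bigr)+(w-1)\beta'
=\sum c_m\,(m'\psi_{m'}-m\psi_m).
\]
Thus $\sum b_m\,m\psi_m=0$, where $b_m=c_m-c_{w-m}$.

By the assumption on $\tau$, this is an identity of functions on $A$. Hence $b_{-m}=-b_m$ for $m\geq2$. We also have $b_{w-m}=-b_m$ for all $m$. Suppose $b\neq0$, and let $M$ be the largest index with $b_M\neq0$. Then $M\geq w/2\geq2$, so $b_{w+M}=-b_{-M}=b_M\neq0$, a contradiction. Therefore $c_m=c_{w-m}$, and $\beta=\beta'$ by \eqref{eq:beta}. So $\Phi$ is symmetric, and $c_m^*=c_{w-m}^*$.

Finally, $c_0^*$ is a nonzero multiple of $\beta$. If $\beta=0$, then \eqref{eq:beta} gives in the same way $c_{-m}=c_m$ for $m\geq2$. The largest $M$ with $c_M\neq0$ then satisfies $c_{w+M}=c_{-M}=c_M$, which is again a contradiction.
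\end{proof}

\subsection{Proof of Theorem~\ref{thm:petri}}
If $h=0$ in (1), then $S=\sum c_{ab}x^ay^b\,dy/y$ is a Laurent polynomial, and the inequality is immediate. So let $h\geq1$.

Choose points $\tau_1,\dots,\tau_h\in A$ that are algebraically independent over $\mathbb Q$. Form a chain $Y_1\cup\dots\cup Y_h$ of copies of $A$, gluing $\tau_i\in Y_i$ to $0\in Y_{i+1}$, and put $p_0$ at $0\in Y_1$. For (1), put $p_1$ at $\tau_h\in Y_h$. For (2), attach at $\tau_h$ a projective line $Y_{h+1}$ carrying $p_1,\dots,p_n$.

The existence of a linear series and a tensor with given discrete invariants is a constructible condition defined over $\mathbb Q$. It holds at a very general point of the moduli space, hence on a dense open set. After a finite base change, it therefore holds on the generic fiber of some smoothing over $\kk[[t]]$ of the curve just built.

Lemma~\ref{lem:specialize} gives Petri tensors $S_i$ on the $Y_i$. Let $u_i$ be the order of $S_i$ at $0\in Y_i$, or at the node if $i=h+1$. By Lemmas~\ref{lem:specialize} and~\ref{lem:elliptic-order},
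\begin{equation}\label{eq:monotone}
u_{i+1}\geq-2-\ord_{\tau_i}S_i\geq u_i.
\end{equation}
In case (1), we get $\ord_{p_0}S+\ord_{p_1}S\leq u_1+(-2-u_h)\leq-2$, as claimed.

We turn to (2). Note that $r\geq2$ by Lemma~\ref{lem:rank}. Since $S$ is regular at $p_0$ and its leading form there is divisible by $(x-y)^2$, we have $u_1\geq2$. Let $\kappa\leq r$ be the order of vanishing of $S_{h+1}$ along the diagonal. Its $\kappa$-th derivative along the diagonal is a nonzero $(\kappa+1)$-differential on $\mathbb P^1$. This differential has order at least $-1-\kappa$ at $p_1,\dots,p_n$, order at least $u_{h+1}-\kappa$ at the node, and no other poles. As its degree is $-2(\kappa+1)$, we obtain
\begin{equation}\label{eq:range}
2\leq u_1\leq\dots\leq u_{h+1}\leq(n-1)(r+1)-1.
\end{equation}

Let $c^{(i)}$ be the sequence of coefficients of the leading form of degree $u_i$ of $S_i$, scaled so that one of them is $1$. Let $F_i$ be the algebraic closure of $\mathbb Q(\tau_1,\dots,\tau_{i-1})$, and let $\delta_i$ be the transcendence degree of $F_i(c^{(i)})$ over $F_i$. The sequence $c^{(i)}$ has at most $r+1$ nonzero terms and satisfies the two relations \eqref{eq:moments}. Hence
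\[
0\leq\delta_i\leq r-2.
\]

Suppose $u_{i+1}=u_i$. Then both inequalities in \eqref{eq:monotone} are equalities. Consider the space of tensors for $\cL|_{Y_i}$ that vanish doubly on the diagonal and have orders at least $u_i$ at $0$ and $-u_i-2$ at $\tau_i$. By Lemma~\ref{lem:elliptic-order}, an element of this space is determined by its terms of degree $u_i$ at $0$. So, up to a scalar, $S_i$ is defined over any algebraically closed field over which $\tau_i$, $\cL|_{Y_i}$ and $c^{(i)}$ are defined. By Lemma~\ref{lem:specialize}(2), so is $c^{(i+1)}$.

We now sort the indices $1\leq i\leq h$ into four types.
\begin{enumerate}[label=(\alph*)]
\item $u_{i+1}>u_i$. Here we use only that $\delta_{i+1}\leq\delta_i+r-2$.
\item $u_{i+1}=u_i$ and $\cL|_{Y_i}$ is not special. The line bundle depends on one parameter, so $\delta_{i+1}\leq\delta_i+1$.
\item $u_{i+1}=u_i$, the bundle $\cL|_{Y_i}$ is special, and $\tau_i$ is algebraic over $F_i(c^{(i)})$. As $\tau_i$ is transcendental over $F_i$, we get $\delta_{i+1}\leq\delta_i-1$.
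\item $u_{i+1}=u_i$, the bundle $\cL|_{Y_i}$ is special, and $\tau_i$ is transcendental over $F_i(c^{(i)})$. Then $\delta_{i+1}\leq\delta_i$.
\end{enumerate}
Let $N_a,N_b,N_c,N_d$ be the numbers of indices of each type. By \eqref{eq:range}, $N_a+1\leq n(r+1)$. Adding the inequalities for the $\delta_i$ gives
\[
N_c\leq(r-2)(N_a+1)+N_b.
\]

Next, $N_b\leq\rho$. Indeed, consider the Eisenbud--Harris limit of $(L,U)$ on the regular model of the smoothing. By \cite[Lemma~3.6]{EH86} and semicontinuity of vanishing orders, $\rho$ is at least the sum of the Brill--Noether numbers of the aspects, adjusted at all nodes and marked points. On rational components these numbers are nonnegative, by the Pl\"ucker formula. On $Y_i$ the number is $1+\sum_j(d-1-a_j-b_{r-j})$, where $(a_j)$ and $(b_j)$ are the vanishing sequences at $0$ and $\tau_i$. We have $a_j+b_{r-j}\leq d$. Since $\tau_i$ has infinite order, equality holds for at most one $j$, and only if $\cL|_{Y_i}$ is special. So this number is nonnegative, and it is positive for indices of type (b).

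Finally, two consecutive indices $i$ and $i+1$ cannot both have type (d). Otherwise Lemma~\ref{lem:rigidity} applies to $S_i$ and $S_{i+1}$, after twisting, with the same $w=u_i+2\geq4$. Let $(c_m^*)$ be the sequence it attaches to $S_i$ at $\tau_i$, and $(c_m)$ the one it attaches to $S_{i+1}$ at $0$. By Lemma~\ref{lem:specialize}(2), they agree up to a scalar and a shift of indices. Both have finite support and are symmetric about $w/2$, so the shift is zero. But $c_0^*\neq0$ and $c_0=0$, a contradiction.

Hence $N_d\leq N_a+N_b+N_c+1$, and
\[
h\leq2(N_a+N_b+N_c)+1\leq4N_b+2(r-1)(N_a+1)-1<4\rho+2n(r^2-1).
\]
This finishes the proof.\qed

\section{Linear series with prescribed leading coefficients}\label{sec:framed}

\subsection{Framed curves}
A \emph{framed curve} is a smooth pointed curve $(Y,p_1,\dots,p_n)$ of genus $h$, together with a line bundle $L$ and, at each $p_j$, a nonzero cotangent vector and a trivialization of $L|_{p_j}$. We assume $n\geq1$, and $n\geq2$ if $h=0$. A rational section of $L$ of order at least $s$ at $p_j$ then has a well-defined coefficient in degree $s$.

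Put $P=\sum p_j$. Let $\mathcal A$ be the sheaf of differential operators of order at most one on $L$ whose symbol vanishes on $P$. Framed curves have no automorphisms. They form a smooth algebraic space $\cN$ of dimension $4h-4+3n$, with tangent space $H^1(Y,\mathcal A(-P))$.

Fix a framed curve and a subspace $U\subset H^0(Y\smallsetminus P,L)$ of dimension $r+1$. For each $j$, fix a basis $f_{j,0},\dots,f_{j,r}$ of $U$ with distinct orders $s_{j,i}$ and leading coefficients one at $p_j$. Let $\cF\to\cN$ be the space of framed curves $(Y',P',L')$ equipped with a linear map
\[
\sigma\colon U\to H^0(Y'\smallsetminus P',L')\quad\text{such that}\quad\ord_{p_j'}\sigma(f_{j,i})\geq s_{j,i}\ \text{ for all }i,j.
\]
Such a map is a global section of a vector bundle $\cE$ on $Y'$, a modification of $U^\vee\otimes L'$ along $P'$, with
\[
\chi(\cE)=(r+1)(\deg L+1-h)-\sum_{j,i}s_{j,i}.
\]
The given data define a point $\sigma_0\in\cF$. Taking the coefficient of $\sigma(f_{j,i})$ in degree $s_{j,i}$, for $i=0,\dots,r$, defines maps $\lead_j\colon\cF\to\kk^{r+1}$. For $I\subseteq\{1,\dots,n\}$, let $\cF_I$ be the fiber of $(\lead_j)_{j\in I}$ through $\sigma_0$, and put
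\[
e_I=\dim\cN+\chi(\cE)-(r+1)|I|.
\]

\begin{thm}\label{thm:framed}
The dimension of $\cF_I$ at $\sigma_0$ is at most $e_I$ in each of the following cases:
\begin{enumerate}
\item $r\leq1$;
\item the pointed curve is very general, $n\leq2$ and $|I|\leq1$;
\item the pointed curve is very general and $h\geq4(r+1)^2n$.
\end{enumerate}
\end{thm}

\subsection{Tangent spaces}

\begin{lemma}\label{lem:tangent}
Let $\sigma$ be a point of $\cF_I$ at which all the leading coefficients are nonzero. If the tangent space there has dimension greater than $e_I$, then there is a Petri tensor $\sum f_i\otimes\omega_i$ with $f_i\in\sigma(U)$, regular away from the marked points, of order at least $-1$ at those indexed by $I$ and at least $0$ at the others.
\end{lemma}

\begin{proof}
We drop the primes from the notation, and put $P_I=\sum_{j\in I}p_j$. Applying operators to $\sigma$ defines a map $\mathcal A(-P)\to\cE(-P_I)$. Represent a first-order deformation of the framed curve by a \v Cech cocycle $\theta$ of $\mathcal A(-P)$. Then $\sigma$ extends to it, with the same leading coefficients along $P_I$, exactly when $\theta\sigma$ is a coboundary in $\cE(-P_I)$. We obtain an exact sequence
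\[
0\to H^0(\cE(-P_I))\to T_\sigma\cF_I\to H^1(\mathcal A(-P))\to H^1(\cE(-P_I)).
\]
If the last map is surjective, the tangent space has dimension $e_I$.

Otherwise, Serre duality gives a nonzero section $S$ of $\cE^\vee\otimes\Omega_Y(P_I)$ that annihilates the image of $\mathcal A(-P)$. Since $\sigma$ is injective, we may view $S$ as a nonzero tensor with first factors in $\sigma(U)$. Pairing with operators of order zero and one gives the two Petri equations. Near $p_j$, with $z$ a local parameter, $\cE^\vee$ has the basis $\sigma(f_{j,i})\otimes z^{-s_{j,i}}$, whose elements have total order zero. This gives the bounds on the orders.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:framed}}
In case (1) there is no tensor as in Lemma~\ref{lem:tangent} at $\sigma_0$, by Lemma~\ref{lem:rank}. In case (2) there is none by Theorem~\ref{thm:petri}(1), where we add a very general second point if $n=1$.

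Consider case (3). We may assume $n\geq2$. We may also assume $I=\{1,\dots,n\}$, since removing an index from $I$ removes $r+1$ equations. Twisting $L$ along $P$, we arrange that all $s_{j,i}\geq0$. Put $d=\deg L$, and let $\rho$ be the Brill--Noether number of $(L,U)$ adjusted at $p_1,\dots,p_n$. Then $\chi(\cE)=\rho-h+(r+1)^2-n\binom{r+1}2$, and so
\begin{equation}\label{eq:expected}
e_I=3h-4+2n+(r+1)^2+\rho-\tfrac12nr(r+3).
\end{equation}

Let $\Sigma\subset G^r_d(Y)$ be the set of linear series whose vanishing sequences at $p_1,\dots,p_n$ are at least those of $U$, and which carry a Petri tensor as in Theorem~\ref{thm:petri}(2). The second factors of such a tensor have poles of order at most $d+1$. The tensors in question are thus the nonzero elements of the kernel of a map of vector bundles, and $\Sigma$ is closed. If $\Sigma$ is empty, Lemma~\ref{lem:tangent} finishes the proof. Otherwise we claim that
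\begin{equation}\label{eq:codim}
\dim\Sigma\leq\rho-\tfrac12nr(r+3).
\end{equation}

Consider the map $G^r_d(Y)\to\Sym^NY$ that sends a linear series to its ramification divisor. It is finite. Indeed, the divisor determines the $(r+1)$-st power of the line bundle, and for a fixed line bundle the map is given by sections of the Pl\"ucker bundle on a Grassmannian. Choose $p_0\in Y$ so that $(Y,p_0,\dots,p_n)$ is very general. The divisor $p_0+\Sym^{m-1}Y$ is ample on $\Sym^mY$ for every $m$ \cite[Chapter~VII, \S2]{ACGH}. Applying this repeatedly, we find a member of $\Sigma$ with ramification weight at least $\dim\Sigma$ at $p_0$. Its Brill--Noether number, adjusted at $p_0,\dots,p_n$, is at most $\rho-\dim\Sigma$. By Theorem~\ref{thm:petri}(2),
\[
4(\rho-\dim\Sigma)>4n(r+1)^2-2n(r^2-1)>2nr(r+3),
\]
which proves \eqref{eq:codim}.

Now let $\mathcal B\subset\cF_I$ be the closed subset where the tangent space has dimension greater than $e_I$. It is enough to bound the dimension of $\mathcal B$ at $\sigma_0$. By Lemma~\ref{lem:tangent}, the fiber of $\mathcal B\to\mathcal M_{h,n}$ over $(Y,P)$ maps to $\Sigma$. A point above a given linear series is determined by the $n$ cotangent vectors and by $\sigma$ up to a scalar, because the leading coefficients then fix the trivializations. Hence
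\[
\dim_{\sigma_0}\mathcal B\leq(3h-3+n)+\dim\Sigma+n+(r+1)^2-1.
\]
By \eqref{eq:expected} and \eqref{eq:codim}, this is at most $e_I$.\qed

\section{The smoothing theorem}\label{sec:smoothing}

\begin{thm}[Smoothing theorem]\label{thm:smoothing}
Let $(C,\pi)$ be an enriched stable curve. Assume that $C$ is large for rank $r$ and that each pointed curve $C_v$ is very general, or else that $r\leq1$. Then every limit $\g^r_d$ on $(C,\pi)$ is realized by a linear series on some smoothing of $(C,\pi)$.
\end{thm}

Fix a limit linear series, with the notation of Definition~\ref{def:lls}, and an edge basis for each edge of $C'$. We will construct a scheme over $\R$ on whose special fiber the limit linear series is a point, and show that this point lifts.

\subsection{The space of smoothings}
Nodal curves equipped with a line bundle form a smooth algebraic stack over $\kk$. Choose a smooth chart $B'$ through the point $(C',\cO(D))$. After an \'etale localization, the universal curve has an equation $x_ex_{\bar e}=\delta_e$ near each node $e$, where the $\delta_e$ are part of a regular system of parameters on $B'$. The universal line bundle $\cL$ has a generator $\epsilon_e$ near that node. We choose these so that, on $C'$, the function $x_e$ agrees with $z_e$ to first order and $\epsilon_e$ agrees at the node with the rational section $1$ of $\cO(D)$.

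Take invertible variables $\alpha_e$, one for each oriented edge, and $\gamma_e$, one for each edge. Let $B$ be the subscheme of the product of $B'\times_\kk\operatorname{Spec}\R$ with this torus defined by
\[
\alpha_e\alpha_{\bar e}\,\delta_e=\pi_e\qquad(e\in E').
\]
It is smooth over $\R$ near the point $b_0$ of its special fiber $B_0$ where all $\alpha_e$ and $\gamma_e$ equal one, and we shrink it around $b_0$. Replace $x_e$ by $\alpha_ex_e$ and $\epsilon_e$ by $\gamma_e\epsilon_e$. The universal curve $\mathcal X\to B$ now has local equations $x_ex_{\bar e}=\pi_e$. Every $\R$-point of $B$ through $b_0$ gives a smoothing of the enriched curve $C'$.

Over $B_0$, the curve $\mathcal X$ is a union of smooth families $\mathcal C_v$, framed by the $dx_e$ and the $\epsilon_e$. This defines a map
\begin{equation}\label{eq:smoothmap}
B_0\longrightarrow\prod_{v\in V'}\cN_v
\end{equation}
to the product of the spaces of framed curves. By gluing, a point of the target is the same as a nodal curve with the given labeled dual graph, with a line bundle, cotangent vectors at the branches, and trivializations at the nodes. So \eqref{eq:smoothmap} is locally a base change of the chart $B'$, and it is smooth.

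\subsection{The vector bundle of a limit linear series}
Let $\mathcal X_v$ be the complement in $\mathcal X$ of the $\mathcal C_u$ with $u\neq v$. Any two of these open sets meet in the generic fiber. The sheaves $M_v\otimes_\R\cO_{\mathcal X_v}$ all restrict to $H\otimes_\K\cO$ there, so they glue to a bundle on the complement of the nodes. Let $\mathcal H$ be its direct image on $\mathcal X$.

\begin{lemma}\label{lem:bundle}
The sheaf $\mathcal H$ is locally free. If $(f_i)$ is the edge basis of $e=uv$, then a basis of $\mathcal H$ near the node is given by the elements
\[
x_e^{-s_i}f_i=x_{\bar e}^{s_i}\,\pi_e^{-s_i}f_i.
\]
\end{lemma}

\begin{proof}
These elements form a basis of $M_u\otimes\cO$ where $x_e$ is invertible, and of $M_v\otimes\cO$ where $x_{\bar e}$ is invertible. Since $x_e,x_{\bar e}$ is a regular sequence, functions extend uniquely across the locus $x_e=x_{\bar e}=0$.
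\end{proof}

Let $\mathcal S\to B$ be the scheme of fiberwise homomorphisms $\sigma\colon\mathcal H\to\cL$, and let $\chi$ be the Euler characteristic of $\mathcal H^\vee\otimes\cL$ on the fibers. The direct image of this bundle is locally represented by a complex of two free modules. Hence, for some $a$,
\begin{equation}\label{eq:equations}
\mathcal S\text{ is cut out in }B\times\mathbb A^a\text{ by }a-\chi\text{ equations.}
\end{equation}

Let $\cF_v\to\cN_v$ and $\cE_v$ be the space and the bundle attached in Section~\ref{sec:framed} to $U_v$ and the reductions of the edge bases. By Lemma~\ref{lem:bundle}, the restriction of $\mathcal H^\vee\otimes\cL$ to $\mathcal C_v$ is $\cE_v$, and the value of a section at a node is its vector of leading coefficients. It follows that
\[
\chi=\sum_v\chi(\cE_v)-(r+1)|E'|,
\]
and that the special fiber $\mathcal S_0$ of $\mathcal S$ is the pullback under \eqref{eq:smoothmap} of
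\[
\mathcal Z=\Bigl\{(\sigma_v)\in\prod_v\cF_v\ \Bigm|\ \lead_e(\sigma_u)=\lead_{\bar e}(\sigma_v)\text{ for each }e=uv\Bigr\}.
\]
The maps $\red_v$ define a point $\sigma_0\in\mathcal S_0$ above $b_0$.

\subsection{The special fiber has the expected dimension}

\begin{prop}\label{prop:dimension}
The dimension of $\mathcal S_0$ at $\sigma_0$ is at most $\dim B_0+\chi$.
\end{prop}

\begin{proof}
We first order the vertices of $C'$. If $r\leq1$, any order will do. Otherwise, the vertices that do not satisfy \eqref{eq:large} have valence at most two. They span a disjoint union of paths, since a cycle among them would be the whole graph, which is excluded. List them first, following each path from one end, and list the other vertices afterwards.

Let $v_1,\dots,v_m$ be this order, and let $I_j$ be the set of edges joining $v_j$ to earlier vertices. Then Theorem~\ref{thm:framed} applies to $\cF_{v_j}$ and $I_j$ for every $j$. Let $\mathcal Z_j\subset\prod_{i\leq j}\cF_{v_i}$ be defined by the equations of the edges among $v_1,\dots,v_j$. The fiber of $\mathcal Z_j\to\mathcal Z_{j-1}$ through our point is $(\cF_{v_j})_{I_j}$. Each edge lies in exactly one $I_j$, so the dimension of $\mathcal Z=\mathcal Z_m$ at our point is at most
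\[
\sum_j\bigl(\dim\cN_{v_j}+\chi(\cE_{v_j})-(r+1)|I_j|\bigr)=\sum_v\dim\cN_v+\chi.
\]
We conclude by the smoothness of \eqref{eq:smoothmap}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:smoothing}}
By Proposition~\ref{prop:dimension}, the equations in \eqref{eq:equations} restrict to part of a system of parameters on $B_0\times\mathbb A^a$ at $\sigma_0$. Complete this system, and lift the additional functions to $B\times\mathbb A^a$. They cut out a subscheme of $\mathcal S$ that is quasi-finite over $\R$ at $\sigma_0$. It is flat there, since its equations form a regular sequence on the fiber \cite[11.3.8]{EGA}. As $\R$ is Henselian, its local ring at $\sigma_0$ is a finite flat $\R$-algebra \cite[18.5.11]{EGA}. This algebra has a homomorphism to the algebraically closed field $\K$, whose image is integral over $\R$ and hence equal to $\R$. We obtain an $\R$-point of $\mathcal S$ through $\sigma_0$.

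This point consists of a smoothing $\X$, a line bundle $\cL$ extending $\cO(D)$, and a homomorphism $\sigma\colon\mathcal H\to\cL$ extending $\sigma_0$. Take an affine open subset of $\X$ that contains the nodes of $C'$ and avoids the support of $D$. On it, lift the section $1$ of $\cO(D)$ to a section $\epsilon$ of $\cL$. Then $\epsilon$ generates $\cL$ at the nodes and at the generic points of $C'$, and its divisor $\mathbf D$ on $X$ specializes to $D$.

Consider the map $H\to H^0(X,\cO(\mathbf D))$ given by $f\mapsto\sigma(f)/\epsilon$. For $f\in M_v$, the function $\sigma(f)/\epsilon$ restricts to $\red_v(f)$ on $C_v$. So it has valuation zero at $v$ if $f\notin\m M_v$. Every nonzero element of $H$ is a scalar multiple of such an $f$. Hence the map is injective, and it identifies $M_v$ with the set of functions in its image $\mathbf H$ that have $\val_v\geq0$. Thus $(\mathbf D,\mathbf H)$ realizes the limit linear series.\qed

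\section{Prescribed smoothings and the Brill--Noether theorem}\label{sec:BN}

Stable curves with dual graph $G$, together with a nonzero element of $T_{p_e}\otimes T_{p_{\bar e}}$ for each edge, form a space of dimension $3g-3$. We say that $(C,\pi)$ is \emph{very general} if $C$, with the elements $a_e\,\partial_{z_e}\otimes\partial_{z_{\bar e}}$, is a very general point of this space. No condition is placed on the lengths $\ell_e$.

\begin{thm}\label{thm:BN}
Let $(C,\pi)$ be a very general enriched curve, with arbitrary dual graph and arbitrary edge lengths, and assume that $C$ is large for rank $r$.
\begin{enumerate}
\item For every smoothing of $(C,\pi)$, every limit $\g^r_d$ has the same reduction as a linear series on the generic fiber.
\item There is a limit $\g^r_d$ on $(C,\pi)$ if and only if $\rho(g,r,d)\geq0$.
\end{enumerate}
\end{thm}

\subsection{Conjugacy of smoothings}

\begin{lemma}\label{lem:conjugate}
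Let $\X$ and $\X'$ be smoothings of a very general enriched stable curve $(C,\pi)$. There is an automorphism $\varphi$ of $\K$, fixing each $t^\lambda$ and preserving the leading term of every series, such that the base change of $\X'$ by $\varphi$ is isomorphic to $\X$ by an isomorphism inducing the identity on $C$. Moreover, $X$ lies in no proper closed subset of $\mathcal M_g$ defined over $\Qbar$.
\end{lemma}

\begin{proof}
Take an \'etale chart of $\overline{\mathcal M}_g$ through $C$, defined over $\Qbar$, with \'etale coordinates $y_1,\dots,y_{3g-3}$ that include the equations of the branches of the boundary. A smoothing is an $\R$-point of the chart, and it is determined by its coordinates. These have the form
\[
y_j=(c_j+\eta_j)\,t^{\lambda_j},\qquad\eta_j\in\m,
\]
where $c_j\in\kk$ and $\lambda_j\geq0$ depend only on $(C,\pi)$. By hypothesis, the $c_j$ are algebraically independent over $\Qbar$. Comparing leading terms shows that the $y_j$ are too. This proves the last assertion.

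Complete the $c_j$ to a transcendence basis of $\kk$, and let $\partial_j$ be the corresponding commuting derivations of $\kk$, so that $\partial_jc_i=\delta_{ij}$. In multi-index notation, put
\[
\varphi_\X\Bigl(\sum_\lambda b_\lambda t^\lambda\Bigr)=\sum_\lambda\sum_{\nu}\frac{\partial^\nu b_\lambda}{\nu!}\,\eta^\nu\,t^\lambda.
\]
The right side is a well-defined Hahn series by Neumann's lemma \cite{Neu49}. By the Leibniz rule, $\varphi_\X$ is a field homomorphism. It fixes $\Qbar$ and the $t^\lambda$, and it preserves leading terms. So $\K$ is an immediate extension of $\varphi_\X(\K)\simeq\K$, and $\varphi_\X$ is surjective. Since $\varphi_\X(c_jt^{\lambda_j})=y_j$, the automorphism $\varphi=\varphi_\X\circ\varphi_{\X'}^{-1}$ takes the coordinates of $\X'$ to those of $\X$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:BN}}
Let $\X$ be a smoothing. By Theorem~\ref{thm:smoothing}, a given limit linear series is realized on some smoothing $\X'$. Apply the automorphism $\varphi$ of Lemma~\ref{lem:conjugate} to the subdivided model and to the linear series on it. Since $\varphi$ preserves leading terms, we obtain a smoothing of the same enriched subdivision $C'$, with generic fiber $X$, and a linear series on $X$. As $\varphi$ fixes the $t^\lambda$ and induces the identity on $\kk$, the divisor $D$ and the spaces $U_v$ and $W_h$ are unchanged. This proves (1).

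By Lemma~\ref{lem:conjugate} and the classical Brill--Noether theorem \cite[Chapter~V]{ACGH}, the curve $X$ carries a $\g^r_d$ if and only if $\rho(g,r,d)\geq0$. Thus (2) follows from (1) and Proposition~\ref{prop:specialization}.\qed

\section{Complementary results}\label{sec:complements}

We show that the hypotheses of the theorems cannot be dropped, and that lattices cannot be avoided in the definition.

\subsection{A limit net with negative Brill--Noether number}
Let $C$ consist of two projective lines $C_u$ and $C_{u'}$ and three curves $C_1,C_2,C_3$ of genus two, where $C_j$ meets $C_u$ at $x_j\in C_j$ and $C_{u'}$ at $y_j\in C_j$. It is a stable curve of genus $8$ with dual graph $K_{2,3}$.

\begin{prop}\label{prop:K23}
A very general enriched curve of this type, with all edge lengths equal to one, carries a limit $\g^2_7$. None of its smoothings carries a $\g^2_7$.
\end{prop}

\begin{proof}
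The second assertion follows from Lemma~\ref{lem:conjugate}, since $\rho(8,2,7)=-1$.

Identify both lines with one copy of $\mathbb P^1$, with the nodes at finite points $q_1,q_2,q_3$ and local parameters $z-q_j$. Let $\pi_j$ and $b_j\pi_j$ be the monomials of the edges from $C_j$ to $C_u$ and to $C_{u'}$, so that $b_j\in\kk^\times$. Let $z_x$ and $z_y$ be the local parameters at $x_j$ and $y_j$. We claim that there are a point $o_j\neq x_j,y_j$ and functions $\phi_{j,0}=1,\phi_{j,1},\phi_{j,2}$ on $C_j$ such that
\[
\phi_{j,i}=z_x^{-i}+\cdots\ \text{ at }x_j,\qquad\phi_{j,i}=b_j^i\,z_y^{-i}+\cdots\ \text{ at }y_j,
\]
with at most a simple pole at $o_j$ and no other poles.

Choose a nonzero regular differential $\omega$ on $C_j$ with $\mathrm{res}_{x_j}(\omega/z_x)+b_j\,\mathrm{res}_{y_j}(\omega/z_y)=0$, and let $o_j$ be a zero of $\omega$. If $\omega$ vanished at one of $x_j,y_j$, it would vanish at both, which is impossible for general points. As $\omega$ spans $H^0(\Omega(-o_j))$, Serre duality gives $\phi_{j,1}$. The function $\phi_{j,2}$ exists because $H^1(\cO(x_j+y_j+o_j))=0$. This proves the claim.

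Let $H$ be the space of polynomials in $z$ of degree at most two over $\K$. Let $M_u=M_{u'}$ consist of those with coefficients in $\R$, with the obvious reduction maps. Let $M_j$ have the basis $\pi_j^{-i}(z-q_j)^i$, $i=0,1,2$, and let $\red_j$ send it to $(\phi_{j,i})$. Then the $(z-q_j)^i$ form an edge basis for both edges at $C_j$. The divisor $D=2(\infty_u)+2(\infty_{u'})+(o_1)+(o_2)+(o_3)$ has degree $7$.
\end{proof}

\subsection{Optimality of the bound}

\begin{prop}\label{prop:optimal}
Let $r\geq2$, $n\geq3$ and $18h<nr(r-1)$. Let $C$ be obtained by attaching smooth curves of positive genus at the marked points of a very general curve $(Y,p_1,\dots,p_n)$ of genus $h$. For every enrichment $\pi$, some limit linear series of rank $r$ on $(C,\pi)$ is realized on no smoothing.
\end{prop}

\begin{proof}
On $Y$, take $D=0$, $U=H^0(\cO((h+r)p_1))$ and $M=\R\otimes U$. On each tail, take any space with the opposite orders at the node, and let $D$ bound its other poles. Since the graph is a tree, any lifts $(f_{j,i})$ to $M$ of bases of $U$ adapted to the $p_j$ are the edge bases of a limit linear series.

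Let $\mathrm{Fl}$ be the flag variety of $U$. Let the pointed curve vary in the open subset of $\mathcal M_{h,n}$ where the orders of $H^0(\cO((h+r)p_1))$ at the marked points are the generic ones, and identify this space with $U$ in all possible ways. Its $n$ flags of vanishing sweep out a subset of $\mathrm{Fl}^n$ of dimension at most $3h-3+n+r(r+2)$. This is less than $\dim\mathrm{Fl}^n=n\binom{r+1}2$, because
\[
3h<\tfrac16nr(r-1)\leq(r-1)\bigl(\tfrac12n(r+2)-(r+3)\bigr).
\]
So there is a nonzero polynomial $\Theta$, on an affine cell of $\mathrm{Fl}^n$ containing our flags, that vanishes on this subset. Put $\ell=\min\ell_e$. Translating our flags by $t^\varepsilon$ times a general vector, with $\varepsilon>0$ small, we find lifts $(f_{j,i})$ at whose flags $\val\Theta<\ell$.

Suppose the resulting limit linear series is realized on $\X$. Modulo $t^\ell$ the nodes persist, so $\X$ contains a deformation $Y'$ of the pointed curve $Y$ over $\R/t^\ell\R$. As in Lemma~\ref{lem:bundle}, $f_{j,i}$ is $x^{s_{j,i}}$ times a unit near the $j$-th node. The lift of $1\in U$ in the edge basis at $p_1$ therefore trivializes $\cO(\mathbf D)$ on $Y'$. This identifies $M/t^\ell M$ with $H^0(Y',\cO((h+r)p_1))$, and the flags of the $(f_{j,i})$ with its flags of vanishing. Hence $\Theta\equiv0$ modulo $t^\ell$ at these flags, a contradiction.
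\end{proof}

The obstruction in this example concerns the lattices. It leaves room for a weaker hypothesis in Theorem~\ref{thm:BN}.

\begin{question}
Does Theorem~\ref{thm:BN} hold as soon as every component of $C$ has positive genus?
\end{question}

\subsection{Lattice configurations and tilings}
Amini and Esteves ask for a description of the polytopes in their tilings of the simplex \cite[Section~10]{AE24}. For the curves of Theorem~\ref{thm:BN} and a fixed degree $d$, the tilings that occur are exactly those of the limit $\g^r_d$'s. If the degree is free, there is no constraint beyond linear algebra.

\begin{prop}
Let $\X$ be any smoothing of any stable curve, and let $(M_v)_{v\in V}$ be any lattices in a $\K$-vector space $H$ of finite dimension. There is an embedding $H\subset\K(X)$ under which $M_v=\{f\in H:\val_vf\geq0\}$ for every $v$.
\end{prop}

\begin{proof}
For each $v$, choose a linear map $H\to\K(X)$ that sends a basis of $M_v$ to functions with linearly independent restrictions to $C_v$. This property is open in the topology defined by $\val_v$. The valuations $\val_v$ are inequivalent, so weak approximation gives one map that has the property for all $v$.
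\end{proof}

\end{document}
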